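\documentclass[oneside,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\DeclareMathOperator{\II}{I}
\DeclareMathOperator{\JJ}{J}
\DeclareMathOperator{\SHI}{SHI}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\newcommand{\SU}{\mathrm{SU}(2)}
\newcommand{\htop}{h_{\mathrm{top}}}

\newtheorem{THE}{Theorem}[section]
\newtheorem{LE}[THE]{Lemma}
\newtheorem{PR}[THE]{Proposition}
\newtheorem{COR}[THE]{Corollary}
\theoremstyle{definition}
\newtheorem{DEF}[THE]{Definition}
\numberwithin{equation}{section}

\title{Instantons and Entropy on $\mathrm{SU}(2)$ Character Varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a mapping class of a closed surface with an odd number $n\ge 3$ of marked points acts on the variety of traceless $\SU$ characters with topological entropy at least the logarithm of its dilatation. As an application, the same bound holds on the full $\SU$ character variety of every compact oriented surface with non-empty boundary. Another application is to the Artin action of the braid group on $(S^2)^n$. In each case the entropy is positive exactly when the class has a pseudo-Anosov component. The proof bounds geometric intersection numbers by the singular instanton Floer homology of mapping tori.
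\end{abstract}

\maketitle

\section{Introduction}

In \cite{Gol97}, Goldman proved that the mapping class group of a surface acts ergodically on its relative $\SU$ character varieties. The dynamics of a single pseudo-Anosov class, a problem raised in \cite{Gol06}, is much less understood. A basic question is whether such a class always has positive topological entropy.

The one-holed torus has been studied in detail by Fried \cite{Fri}, Brown \cite{Bro} and Cantat \cite{Can}. Hadari \cite{Had} computed the algebraic entropy for general surfaces, but this gives no lower bound for the entropy on the compact real form. Yomdin's theorem \cite{Yom} bounds entropy below by the action on cohomology, which gives nothing for pure braids or for the Torelli group. Smith \cite{Smi} used Floer theory to obtain exponential growth for pseudo-Anosov classes on the odd character variety in genus two. Daemi and Scaduto \cite{DS} have used instanton homology to study the symplectic action on the character varieties of punctured surfaces. We know of no earlier entropy bound that covers all pseudo-Anosov classes beyond such cases of low complexity.

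In this paper we answer the question for punctured surfaces of every genus. Let $\Sigma$ be a closed connected oriented surface of genus $g$ and let $P\subset\Sigma$ be a set of $n$ points. The \emph{traceless character variety} $X=X(\Sigma,P)$ consists of the conjugacy classes of homomorphisms $\pi_1(\Sigma-P)\to\SU$ that send a small loop around each point of $P$ to an element of trace zero. When $n$ is odd, $X$ is a closed symplectic manifold. A mapping class $\phi$ of $(\Sigma,P)$ acts on it by $\phi_X[\rho]=[\rho\circ\phi_*^{-1}]$. We write $\lambda(\phi)$ for the largest dilatation of a pseudo-Anosov component of $\phi$, and set $\lambda(\phi)=1$ if there is no such component.

\begin{THE}\label{main}
Suppose $n\ge3$ is odd. For every orientation-preserving mapping class $\phi$ of $(\Sigma,P)$, we have
\[
\htop(\phi_X)\ge\log\lambda(\phi).
\]
\end{THE}

There is no parity condition for surfaces with boundary. Let $S$ be a compact connected oriented surface with $\partial S\neq\emptyset$, and let $Q$ be a finite, possibly empty, subset of its interior. Choose a base point on $\partial S$. Let $R(S,Q)$ be the space of homomorphisms $\pi_1(S-Q)\to\SU$ that are traceless around $Q$. It is a product of copies of $\SU$ and $S^2$.

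\begin{COR}\label{bordered}
Let $\phi$ be a diffeomorphism of $(S,Q)$ that fixes $\partial S$ pointwise. Then $\phi$ has the same topological entropy $h$ on $R(S,Q)$ and on $R(S,Q)/\SU$, and
\[
\log\lambda(\phi)\le h\le \dim R(S,Q)\cdot\log\lambda(\phi).
\]
\end{COR}

The upper bound is elementary. For $Q=\emptyset$ the quotient is the full $\SU$ character variety of $S$. When $S$ is a disk, we obtain the Artin action of the braid group on $(S^2)^{|Q|}$. For the one-holed torus the lower bound is an equality by \cite{Can}. Our argument does not cover closed surfaces without marked points, or the singular varieties $X(\Sigma,P)$ with $n$ even.

Theorem \ref{main} follows from an estimate that involves no iteration. A mapping class is \emph{pure} if it fixes each point of $P$. We write $i(\cdot,\cdot)$ for the geometric intersection number. For a smooth map $f:X\to X$, let $v(f)$ be the volume of its graph in $X\times X$ with respect to a fixed product metric.

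\begin{THE}\label{volume}
Suppose $n\ge3$ is odd. For each essential non-peripheral simple closed curve $c\subset\Sigma-P$ there is a constant $C$ such that
\[
i(c,\psi(c))\le C\,v(\psi_X)
\]
for all pure mapping classes $\psi$.
\end{THE}

The two sides are compared through the singular instanton Floer homology of the mapping torus of $\psi$. Here we use the method of Xie's work on annular instanton homology \cite[Section 4.5]{AHI}, which builds on Kronheimer and Mrowka \cite{KM:suture,KM:Kh} and Street \cite{Street}. In that method an extremal eigenspace of a surface operator $\mu$ is identified with the sutured instanton homology of the complement of the surface, and auxiliary ``earrings'' are removed by the unoriented skein triangle. In \cite{AHI} this shows that an eigenspace is non-zero. We need a bound on its dimension, which we obtain by using the top and bottom eigenspaces of a second surface at the same time.

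\begin{THE}\label{intersection}
Let $F$ be a compact connected oriented surface with at least three boundary components. Let $a,b\subset F$ be non-peripheral simple closed curves that are non-zero in $H_1(F)$. Let $M(a,b)$ be the sutured manifold with Heegaard diagram $(F,a,b)$. Then
\[
\dim\SHI(M(a,b))\ge i(a,b).
\]
\end{THE}

In theories defined by counting holomorphic disks, results of this kind go back to Khovanov and Seidel \cite{KS} and to Lipshitz, Ozsv\'ath and Thurston \cite{LOT}. The passage from Floer ranks to volume growth is also a known device in symplectic dynamics \cite{FS,CGG}. We use holonomy perturbations in place of Hamiltonian ones, so no form of the Atiyah--Floer conjecture is needed.

Section \ref{sec:char} reviews twist flows and relates fixed point counts to volume. Theorem \ref{intersection} is proved in Section \ref{sec:sutured}. In Section \ref{sec:tori} we bound the instanton homology of a mapping torus from below and from above. Theorem \ref{volume}, Theorem \ref{main} and Corollary \ref{bordered} are derived in Section \ref{sec:app}.

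All Floer homology groups have complex coefficients. From now on $n\ge3$ is odd, and $F$ is the complement of small open disks around $P$ unless we say otherwise.

\section{Character Varieties and Volume Growth}\label{sec:char}

\subsection{Twist flows}
A product of an odd number of traceless elements of a circle subgroup of $\SU$ is traceless, so it is not $1$. Hence every point of $X$ is an irreducible representation, and $X$ is a closed manifold of dimension $6g-6+2n$. We also view its points as flat connections.

Let $c\subset F$ be an oriented simple closed curve with neighborhood $N(c)=S^1\times[-1,1]$. Let $\beta$ be the pull-back to $N(c)$ of a $1$-form of integral $1$ with compact support in $(-1,1)$. For a connection $B$, define a section of the adjoint bundle over $N(c)$ by
\[
H(B)=\tfrac12(h-h^{-1}),
\]
where $h$ is the holonomy around the circle $S^1\times\{u\}$ through the given point. If $B$ is flat, then $H(B)$ is parallel and $B+tH(B)\beta$ is flat. This defines a smooth flow $T_c^t$ on $X$.

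Up to a constant rescaling of time, $T_c^t$ is the Hamiltonian flow of $[\rho]\mapsto\tr\rho(c)$ \cite{Gol86}. By \cite{GX}, there are simple closed curves $c_1,\dots,c_m$ whose Hamiltonian vector fields span $TX$ at every point. We fix such curves and put
\[
\Phi_t=T_{c_m}^{t_m}\circ\cdots\circ T_{c_1}^{t_1},\qquad t\in\mathbb R^m.
\]
For a closed $1$-manifold $\omega\subset F$, let $\epsilon_\omega$ be the involution of $X$ that multiplies $\rho(x)$ by $(-1)^{x\cdot\omega}$. In particular $\epsilon_\emptyset$ is the identity.

\subsection{Counting fixed points}
The next lemma is a standard Crofton-type inequality (cf.\ \cite{CGG}).

\begin{LE}\label{crofton}
There is a constant $C_0$ with the following property. For every smooth map $f:X\to X$ there is a $t\in\mathbb R^m$ such that all fixed points of $\Phi_t\circ f$ are non-degenerate and
\[
\#\Fix(\Phi_t\circ f)\le C_0\,v(f).
\]
\end{LE}

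\begin{proof}
By the choice of the curves, there is an open ball $U\subset\mathbb R^m$ about $0$ such that
\[
q:\mathbb R^m\times X\to X\times X,\qquad q(t,y)=(\Phi_t(y),y)
\]
is a submersion near $\overline U\times X$. Let $Z\subset U\times X$ be the preimage of the graph of $f$. It is an $m$-dimensional submanifold. Finitely many charts in which $q$ is a linear projection cover $\overline U\times X$. Therefore $\vol(Z)\le C\,v(f)$, with $C$ independent of $f$.

The fiber of the projection $Z\to U$ over $t$ is in bijection with $\Fix(\Phi_t\circ f)$. The point $t$ is a regular value exactly when these fixed points are non-degenerate. The projection does not increase distances, so the area formula gives
\[
\int_U\#\Fix(\Phi_t\circ f)\,dt\le\vol(Z)\le C\,v(f).
\]
The lemma now follows from Sard's theorem.
\end{proof}

If $f_1,f_2$ are diffeomorphisms, then the graph of $f_1ff_2$ is the image of the graph of $f$ under $f_2^{-1}\times f_1$. Hence
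\begin{equation}\label{compose}
v(f_1ff_2)\le C(f_1,f_2)\,v(f).
\end{equation}

Yomdin's theorem \cite{Yom} says that, under iteration of a $C^\infty$ self-map of a closed manifold, the volume of a compact smooth submanifold grows at an exponential rate no larger than the topological entropy. Applying it to $\mathrm{id}\times f$ and the diagonal, we obtain
\begin{equation}\label{yomdin}
\limsup_{k\to\infty}\frac1k\log v(f^k)\le\htop(f).
\end{equation}

\section{Sutured Instanton Homology and Intersection Numbers}\label{sec:sutured}

\subsection{Sutured instanton homology}
For a balanced sutured manifold $(M,\gamma)$, we abbreviate $\dim\SHI(M,\gamma)$ to $d(M,\gamma)$. We will use four known results.

\begin{PR}[{\cite[Section 7]{KM:suture}}]\label{basic}
The number $d$ equals $1$ for a product sutured manifold and is positive for a taut one. It is multiplicative under disjoint union and is unchanged by attaching a product $1$-handle.

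Let $S$ be a decomposing surface with no closed components. Suppose that, in each component $V$ of $R(\gamma)$, the closed components of $S\cap V$ are parallel, coherently oriented and non-zero in $H_1(V)$. If decomposition along $S$ gives the balanced sutured manifold $(M',\gamma')$, then $d(M',\gamma')\le d(M,\gamma)$.
\end{PR}

\begin{PR}[{\cite{Li}, \cite[Section 2.3]{GL}, \cite[Section 2]{LY}}]\label{grading}
Let $S\subset M$ be a properly embedded oriented surface with no closed components, each of whose boundary components meets $\gamma$. Suppose
\[
N=\tfrac12|\partial S\cap\gamma|-\chi(S)
\]
is even. Then $S$ extends to a closed surface $\bar S$ in a closure of $(M,\gamma)$. The generalized eigenspaces of $\mu(\bar S)$ on $\SHI(M,\gamma)$ for the eigenvalues $N$ and $-N$ are the sutured instanton homologies of the decompositions $M_S$ and $M_{-S}$ along $S$ and $-S$, provided these are balanced. In particular, if $N>0$, then
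\[
d(M,\gamma)\ge d(M_S)+d(M_{-S}).
\]
\end{PR}

Suppose a simple closed curve $\alpha\subset\partial M$ meets $\gamma$ transversely in two points. Attach a $2$-handle along $\alpha$, and join the two loose ends of the suture by an arc on each of the two new boundary disks. The result $(M_\alpha,\gamma_\alpha)$ is called the \emph{contact $2$-handle attachment} along $\alpha$. Write $\tau_\alpha$ for the Dehn twist along $\alpha$.

\begin{PR}[{\cite[Lemma 3.21]{LY}; see also \cite[Section 2.2]{BhLY}}]\label{triangle}
Suppose $(M_\alpha,\gamma_\alpha)$ is balanced. For either sign, there is an exact triangle relating the sutured instanton homologies of $(M,\gamma)$, $(M,\tau_\alpha^{\pm1}\gamma)$ and $(M_\alpha,\gamma_\alpha)$. Hence
\[
d(M,\tau_\alpha^{\pm1}\gamma)\le d(M,\gamma)+d(M_\alpha,\gamma_\alpha).
\]
\end{PR}

\begin{PR}[{\cite[Theorem 1.1]{BLY}}]\label{generators}
The number $d(M,\gamma)$ is at most the number of generators in any admissible Heegaard diagram for $(M,\gamma)$.
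\end{PR}

\subsection{Sutures associated to arcs}
In the rest of this section $F$ and $b$ are as in Theorem \ref{intersection}. Let $M_b$ be obtained from $F\times[0,1]$ by attaching a $2$-handle along $b\times\{1\}$. For a homologically non-trivial simple closed curve $a$, the manifold $M(a,b)$ is obtained from $M_b$ by attaching a $2$-handle along $a\times\{0\}$. Its suture is $\partial F\times\{0\}$, with $R_-$ at the bottom.

\begin{DEF}
Let $s\subset F$ be a properly embedded arc. We define $\gamma_s$ to be the suture on $M_b$ whose negative region is $(F-N(s))\times\{0\}$. We set
\[
r(s)=d(M_b,\gamma_s).
\]
\end{DEF}

Thus the strip $N(s)\times\{0\}$ belongs to the positive region. Both regions have Euler characteristic $\chi(F)+1$. Neither has a closed component, because each component of $F-b$ meets $\partial F$. So $(M_b,\gamma_s)$ is balanced. The number $r(s)$ depends only on the isotopy class of $s$, where the ends may slide along $\partial F$.

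These definitions also make sense on a surface $F'$ obtained by attaching a band to $F$. We then write $M_b'$, $M'(a,b)$ and $r'$. Attaching the band adds a product $1$-handle, so $r'(s)=r(s)$ for an arc $s\subset F$ disjoint from the band.

\begin{LE}\label{closeup}
Let $F'$ be obtained by attaching a band $h$ at the ends of $s$, and let $\hat s$ be the union of $s$ and the core of $h$. Then $M'(\hat s,b)\cong(M_b,\gamma_s)$. Consequently
\[
r(s)\le i(s,b),
\]
and $r(s)=1$ if $s$ meets $b$ transversely in one point.
\end{LE}

\begin{proof}
The $2$-handle along $\hat s$ cancels the $1$-handle $h\times[0,1]$. Together they form a ball attached to $M_b$ along a disk containing $N(s)\times\{0\}$. On the free boundary of this ball, the positive region is a strip running from one foot of $h$ to the other, with the negative region on both sides. This is the suture $\gamma_s$.

The classes of $\hat s$ and $b$ are linearly independent in $H_1(F';\mathbb Q)$, since only $\hat s$ crosses the band and $[b]\neq0$. So $(F',\hat s,b)$ has no non-zero periodic domain and is admissible. Put $s$ in minimal position with $b$ and apply Proposition \ref{generators}. If there is one intersection point, the two $2$-handles cancel and leave a product sutured manifold.
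\end{proof}

\begin{LE}\label{twist}
Suppose a simple closed curve $x$ meets the arc $s$ transversely in one point. Then
\[
r(\tau_x^{\pm1}s)\le r(s)+d(M(x,b)).
\]
The same holds on $F'$.
\end{LE}

\begin{proof}
The curve $x\times\{0\}$ meets $\gamma_s$ in two points, and twisting $\gamma_s$ along it gives $\gamma_{\tau_x^{\pm1}s}$. A contact $2$-handle attached along this curve cuts the positive strip $N(s)\times\{0\}$ into two fingers. Both fingers can be retracted to $\partial F\times\{0\}$, so the result is $M(x,b)$. Now apply Proposition \ref{triangle}.
\end{proof}

\begin{LE}\label{split}
Let $F'=F\cup h$, and let $z\subset F'$ be an arc that crosses the co-core of $h$ exactly once. Cutting along the co-core divides $z$ into two arcs $s,s'$ in $F$. Then
\[
r'(z)\ge r(s)+r(s').
\]
\end{LE}

\begin{proof}
Let $D\subset M_b'$ be the product of the co-core with $[0,1]$. Its boundary meets $\gamma_z$ in four points: the two ends of the co-core, and two points on the sides of $N(z)$.

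Decomposing along $D$ gives the manifold $M_b$ with two new faces, one positive and one negative. The half of $N(z)$ that ends on the positive face remains a positive strip attached at both ends. The negative face joins the two sides of the other half, which therefore becomes a finger and can be retracted. So the decompositions along $D$ and $-D$ are $(M_b,\gamma_s)$ and $(M_b,\gamma_{s'})$, in some order.

Let $S$ consist of two parallel copies of $D$ with the same orientation. The decompositions along $\pm S$ are the same two manifolds, each together with a ball carrying a connected suture. For this surface $N=4-2=2$. The lemma follows from Propositions \ref{grading} and \ref{basic}.
\end{proof}

\subsection{The Ptolemy inequality}
We regard the boundary components of $F$ as punctures and its arcs as ideal arcs. Consider an ideal quadrilateral with sides $s_1,s_2,s_3,s_4$ in cyclic order and diagonals $e,e'$. Some sides or vertices may be identified. The intersection numbers with the simple closed curve $b$ satisfy the tropical Ptolemy relation (see \cite{FT})
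\begin{equation}\label{tropical}
i(e,b)+i(e',b)=\max\{i(s_1,b)+i(s_3,b),\ i(s_2,b)+i(s_4,b)\}.
\end{equation}

\begin{PR}\label{ptolemy}
For every ideal quadrilateral,
\[
r(e)+r(e')\ge\max\{r(s_1)+r(s_3),\ r(s_2)+r(s_4)\}.
\]
\end{PR}

\begin{proof}
Attach a band $h$ to $F$ at the ends of $e'$, and let $x=\hat e'\subset F'$. The curve $x$ meets $e$ once. By Lemmas \ref{twist} and \ref{closeup},
\[
r'(\tau_x^{\pm1}e)\le r'(e)+d(M'(x,b))=r(e)+r(e').
\]
The arc $\tau_x^{\pm1}e$ follows $e$ to the center of the quadrilateral and turns along $e'$. It then crosses $h$, returns along the other half of $e'$, and finishes along $e$. Cutting it at the co-core of $h$ therefore gives a pair of opposite sides. One sign gives $s_1,s_3$ and the other gives $s_2,s_4$. Lemma \ref{split} completes the proof.
\end{proof}

\begin{PR}\label{arcs}
For every essential arc $s\subset F$, we have $r(s)=i(s,b)$.
\end{PR}

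\begin{proof}
We first construct an ideal triangulation for whose edges the equality holds. Each component of $F-b$ contains a puncture, and there are at least three punctures. So we can enlarge a neighborhood of $b$ to an annulus whose two boundary circles are ideal loops at distinct punctures, with no puncture in its interior. These loops are essential because $b$ is non-peripheral. Two arcs crossing $b$ once divide the annulus into two triangles. Extend these four arcs to an ideal triangulation. Every edge meets $b$ at most once, so Lemma \ref{closeup} gives the equality for every edge.

Suppose the equality holds for all edges of a triangulation, and flip an edge $e$ to $e'$. Proposition \ref{ptolemy} and \eqref{tropical} give
\[
i(e,b)+r(e')\ge i(e,b)+i(e',b).
\]
Lemma \ref{closeup} gives $r(e')\le i(e',b)$, so the equality holds for $e'$. Any two ideal triangulations are related by flips \cite{Hat}, and every essential arc is an edge of some triangulation.
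\end{proof}

\begin{proof}[Proof of Theorem \ref{intersection}]
Since $a$ is non-zero in $H_1(F)$, there is an arc $s$ meeting it transversely in one point. Each arc $\tau_a^ks$ also meets $a$ once and is therefore essential. Applying Lemma \ref{twist} $k$ times and using Proposition \ref{arcs}, we obtain
\[
i(\tau_a^ks,b)\le i(s,b)+k\,d(M(a,b)).
\]
On the other hand, the standard estimate for Dehn twists \cite[Appendix A]{FLP}, applied in the double of $F$, gives
\[
i(\tau_a^ks,b)\ge k\,i(a,b)-i(s,b).
\]
Divide by $k$ and let $k\to\infty$.
\end{proof}

\section{Instanton Floer Homology for Mapping Tori}\label{sec:tori}

Represent a pure mapping class by a diffeomorphism $\psi$ that is the identity outside the interior of $F$. Let
\[
Y_\psi=\Sigma\times[0,1]/(x,1)\sim(\psi(x),0),\qquad K=P\times S^1\subset Y_\psi .
\]
Let $\omega$ be either empty or a simple closed curve in a fiber $F\times\{\mathrm{pt}\}$. A fiber meets $K$ in an odd number of points, so $(Y_\psi,K,\omega)$ is an admissible triple. Its singular instanton Floer homology $\II(Y_\psi,K,\omega)$ is defined in \cite{KM:YAFT,KM:Kh}. The critical points of the unperturbed Chern--Simons functional are the flat $\SU$ connections on the complement of $K\cup\omega$ with traceless holonomy around $K$ and holonomy $-1$ around $\omega$.

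\subsection{A lower bound}
We call a simple closed curve $a\subset F$ \emph{good} if either $g>0$ and $a$ is non-separating, or $g=0$ and $a$ has at least two marked points on each side. A good curve satisfies the hypotheses of Theorem \ref{intersection}. Moreover, each component of the surface obtained by compressing $F$ along it has at least two boundary components.

Give $a\times\{0\}\subset Y_\psi$ the framing from the fiber. Let $\tau$ be the Dehn twist along $a$, with its sign chosen so that $(+1)$-surgery on this knot produces $Y_{\tau\psi}$. Let $Y^0$ be the result of $0$-surgery.

\begin{THE}\label{lower}
If $a$ is good, then
\[
i(a,\psi(a))\le 2^n\big(\dim\II(Y_\psi,K,a)+\dim\II(Y_{\tau\psi},K,\emptyset)\big).
\]
\end{THE}

\begin{proof}
Let $Y$ be one of $Y_\psi$, $Y_{\tau\psi}$ and $Y^0$. Add a small meridian to each component of $K$, and join it to that component by an arc. Let $m$ be the union of these meridians and $u$ the union of the arcs. Define
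\[
\JJ(Y,\omega)=\II(Y,K\cup m,\omega\cup u).
\]
We use three properties of this group.

First, apply the unoriented skein triangle of \cite{KM:Kh} at a crossing between a component of $K$ and its meridian. Both of the other terms are the group with that meridian and its arc removed. All the triples involved are admissible, since they still contain a fiber meeting the link in $n$ points. Removing the meridians one at a time, as in \cite[Section 4.5]{AHI}, gives
\begin{equation}\label{earrings}
\dim\JJ(Y,\omega)\le2^n\dim\II(Y,K,\omega).
\end{equation}

Second, perform torus excision along the boundaries of neighborhoods of each component and its meridian. This identifies $\JJ(Y,\omega)$ with the generalized $2$-eigenspace of $\mu(\mathrm{pt})$ on the non-singular instanton homology of a closure of $(E,\Gamma)$, with $\omega$ added to the bundle. Here $E$ is the exterior of $K$, and $\Gamma$ consists of two meridians on each boundary torus. In particular
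\begin{equation}\label{khi}
\JJ(Y,\emptyset)\cong\SHI(E,\Gamma).
\end{equation}
See \cite[Proposition 1.4]{KM:Kh} for knots and \cite{Xie:earrings}, \cite[Section 4.5]{AHI} for links. The excision takes place near the link, so it applies in any $Y$.

Third, apply Floer's surgery triangle \cite{BD,Sca} to the knot $a$ in this closure. Its maps commute with $\mu(\mathrm{pt})$. In this triangle the core of one of the three fillings is added to the bundle, and by cyclic symmetry we may choose that filling to be $Y_\psi$. Hence
\begin{equation}\label{surgery}
\dim\JJ(Y^0,\emptyset)\le\dim\JJ(Y_\psi,a)+\dim\JJ(Y_{\tau\psi},\emptyset).
\end{equation}

By \eqref{earrings}, \eqref{khi} and \eqref{surgery}, it remains to prove
\[
d(E^0,\Gamma)\ge i(a,\psi(a)),
\]
where $E^0$ is the exterior of $K$ in $Y^0$. Put $b=\psi^{-1}(a)$. The manifold $E^0$ is obtained from $M(a,b)$ by gluing its top to its bottom. Let $R\subset E^0$ be the gluing surface, which is $F$ compressed along $a$. It has no closed components. Its boundary consists of one meridian on each torus, and we place these meridians in $R_+(\Gamma)$.

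Decomposing along $R$, suitably oriented, gives $M(a,b)$ with each suture replaced by three parallel copies. For one such triple, take a boundary-parallel annulus that encloses it and runs from the bottom face to the top face. Since $a$ and $b$ are good, both boundary curves of this annulus are homologically non-trivial in the components of $R_\pm$ that contain them. Decomposing along the annulus replaces the triple by a single suture. It also splits off a solid torus with four longitudinal sutures, which is taut.

Do this for each triple in turn. Proposition \ref{basic} and Theorem \ref{intersection} give
\[
d(E^0,\Gamma)\ge d(M(a,b))\ge i(a,b)=i(a,\psi(a)).\qedhere
\]
\end{proof}

\subsection{An upper bound}
The relation between holonomy perturbations and twist flows is known; see \cite{BD,HK}. We include the argument because we also need its first-order version.

\begin{PR}\label{critical}
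Suppose all fixed points of $f=\Phi_t\circ\epsilon_\omega\circ\psi_X$ are non-degenerate. Then
\[
\dim\II(Y_\psi,K,\omega)\le2\,\#\Fix(f).
\]
\end{PR}

\begin{proof}
Place $\omega$ at a small positive level. Above it choose disjoint closed intervals $I_1,\dots,I_m\subset(0,1)$ in increasing order. Let $\chi_j$ be a function on $I_j$ that is $0$ near the lower end and $1$ near the upper end. Let $\beta_j$ be the $1$-form on $N(c_j)$ from Section \ref{sec:char}.

On the solid torus $N(c_j)\times I_j$, the form $\eta_j=d(\chi_j\beta_j)$ is pulled back from a compactly supported $2$-form on a meridian disk. For a connection $A$, define $H_j(A)$ on this solid torus from the holonomies around the circles parallel to $c_j$, as in Section \ref{sec:char}.

Integrating the traces of these holonomies against $t_j\eta_j$ and summing over $j$ gives a holonomy perturbation. After multiplying it by a universal constant, the critical points of the perturbed functional are the solutions of
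\begin{equation}\label{perturbed}
F_A=\sum_jt_jH_j(A)\,\eta_j .
\end{equation}

Consider a solution on the slab $\Sigma\times I_j$. Its curvature vanishes on every plane containing the direction of $c_j$. So parallel transport in the transverse directions intertwines the holonomies around the circles, and $H_j(A)$ is parallel. It follows that
\[
A'=A-t_jH_j(A)\chi_j\beta_j
\]
is flat on the slab. The correction term has no component along $c_j$, so $H_j(A')=H_j(A)$. Conversely, the same formula produces a solution from any flat connection $A'$.

This is a gauge-equivariant bijection between solutions on the slab and flat connections on the slab. The restrictions of a solution to the bottom and top of the slab differ by $T_{c_j}^{t_j}$.

Start at level $1$ and go once around the mapping torus. The gluing applies $\psi_X$, the level containing $\omega$ applies $\epsilon_\omega$, and the slabs apply $\Phi_t$. A solution of \eqref{perturbed} is therefore, up to gauge equivalence, a fixed point $[\rho]$ of $f$ together with an isomorphism between the initial and final flat connections on the fiber. Since $\rho$ is irreducible, there are exactly two such isomorphisms. Thus there are $2\,\#\Fix(f)$ critical points, and all are irreducible.

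We next check non-degeneracy. An element of the kernel of the Hessian at $A$ is represented by a $1$-form $\dot A$ such that $A+\varepsilon\dot A$ solves \eqref{perturbed} modulo $\varepsilon^2$. The computation above uses only algebraic identities for holonomy and curvature. It is therefore valid for connections with coefficients in $\mathbb R[\varepsilon]/(\varepsilon^2)$.

So the restriction of $\dot A$ to a fiber determines a vector in $T_{[\rho]}X$ that is fixed by $df$. This vector is zero by hypothesis. By the bijection on each slab, $\dot A$ is then an infinitesimal gauge transformation on the cut-open manifold $\Sigma\times[0,1]$. The failure of this transformation to match at the two ends is a parallel section of the adjoint bundle over the fiber. It vanishes because $\rho$ is irreducible. Hence the kernel of the Hessian is zero.

Finally, a further small perturbation vanishing near the critical points makes the moduli spaces of trajectories regular without changing the critical set \cite[Section 3]{KM:YAFT}. The usual continuation maps identify the resulting homology with $\II(Y_\psi,K,\omega)$. Reducibles do not interfere, because the critical points of both functionals are irreducible. The chain complex has $2\,\#\Fix(f)$ generators, which proves the inequality.
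\end{proof}

Combining Proposition \ref{critical} with Lemma \ref{crofton}, we obtain the following.

\begin{COR}\label{upper}
For every pure mapping class $\psi$,
\[
\dim\II(Y_\psi,K,\omega)\le2C_0\,v(\epsilon_\omega\circ\psi_X),
\]
where $C_0$ is independent of $\psi$ and $\omega$.
\end{COR}

\section{Applications to Entropy}\label{sec:app}

\begin{proof}[Proof of Theorem \ref{volume}]
Let $a$ be a good curve. By Theorem \ref{lower}, Corollary \ref{upper} and \eqref{compose}, there is a constant $C_a$ such that
\begin{equation}\label{goodbound}
i(a,\psi(a))\le2^{n+1}C_0\big(v(\epsilon_a\psi_X)+v(\tau_X\psi_X)\big)\le C_a\,v(\psi_X)
\end{equation}
for all pure $\psi$. If $g=0$, then $c$ is good and we are done.

Suppose $g>0$. Choose non-separating curves $a_1,\dots,a_l$ that fill $F$. By compactness of the space of projective measured laminations, there is a constant $C$ with
\[
i(c,x)\le C\sum_j i(a_j,x)
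\]
for every simple closed curve $x$. Write $a_j=f_j(a)$, where the $f_j$ are pure mapping classes. Using the last inequality twice, we get
\[
i(c,\psi(c))\le C^2\sum_{j,k}i(a_j,\psi(a_k))=C^2\sum_{j,k}i\big(a,f_j^{-1}\psi f_k(a)\big).
\]
Now apply \eqref{goodbound} and \eqref{compose} to each of the finitely many terms.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We may assume $\lambda=\lambda(\phi)>1$. Replacing $\phi$ by a power multiplies both sides of the inequality by the same integer. So we may also assume that $\phi$ is pure and preserves an essential subsurface on which it is pseudo-Anosov with dilatation $\lambda$.

Let $c$ be an essential non-peripheral curve in this subsurface. Then $\lambda^{-k}i(c,\phi^k(c))$ tends to a positive limit \cite[Expos\'e 12]{FLP}. By Theorem \ref{volume} and \eqref{yomdin},
\[
\log\lambda\le\limsup_{k\to\infty}\frac1k\log v(\phi_X^k)\le\htop(\phi_X).\qedhere
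\]
\end{proof}

\begin{proof}[Proof of Corollary \ref{bordered}]
We use Bowen's inequality \cite[Theorem 17]{Bow}: for a factor map between compact dynamical systems, the entropy upstairs is at most the entropy downstairs plus the supremum of the entropies of the fibers.

Write $R=R(S,Q)$. The action of $\phi$ commutes with conjugation. Thus the orbits of $g\rho g^{-1}$ and $g'\rho g'^{-1}$ stay within a fixed multiple of $\mathrm{dist}(g,g')$ of each other for all time. The fibers of $R\to R/\SU$ therefore have entropy zero, and the two entropies in the statement agree.

Cap each boundary component of $S$ with a disk containing two or three marked points, so that the total number $n$ of marked points is odd and at least three. Let $(\Sigma,P)$ be the result, and extend $\phi$ by the identity to $\hat\phi$. Every pseudo-Anosov component of $\phi$ is one of $\hat\phi$, so $\lambda(\hat\phi)\ge\lambda(\phi)$.

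The group $\pi_1(\Sigma-P)$ is generated by $\pi_1(S-Q)$ and loops around the new marked points. The automorphism $\hat\phi_*$ conjugates each of these loops by an element of $\pi_1(S-Q)$. Let $\hat R$ be the space of traceless representations of $\pi_1(\Sigma-P)$. It is a closed invariant subset of $R\times(S^2)^{n-|Q|}$, on which $\hat\phi$ acts as a skew product over $\phi$ by isometries of the second factor. Also $X(\Sigma,P)$ is a quotient of $\hat R$. Bowen's inequality and Theorem \ref{main} give
\[
h\ge\htop(\hat\phi|_{\hat R})\ge\htop(\hat\phi_X)\ge\log\lambda(\phi).
\]

For the upper bound, fix free generators of $\pi_1(S-Q)$. The Lipschitz constant of $\phi^k$ on $R$ is at most a constant times the maximal word length of their images under $\phi_*^{-k}$. By the Nielsen--Thurston classification, these lengths grow at exponential rate at most $\log\lambda(\phi)$; see \cite[Expos\'e 10]{FLP}. The entropy of an $L$-Lipschitz self-map of $R$, with $L\ge1$, is at most $\dim R\cdot\log L$. Apply this to $\phi^k$, divide by $k$, and let $k\to\infty$.
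\end{proof}

After passing to a pure power, $X(\Sigma,P)$ is a quotient of a closed invariant subset of $R(F,\emptyset)$. So the upper bound applies to it as well, and we conclude the following.

\begin{COR}
On each of the varieties in Theorem \ref{main} and Corollary \ref{bordered}, a mapping class has positive topological entropy if and only if it has a pseudo-Anosov component.
\end{COR}

\begin{thebibliography}{KM11b}

\bibitem[BLY23]{BLY} J.~A. Baldwin, Z.~Li and F.~Ye, \emph{Sutured instanton homology and Heegaard diagrams}, Compos. Math. \textbf{159} (2023).

\bibitem[BhLY]{BhLY} D.~Bhat, Z.~Li and F.~Ye, \emph{Instanton $2$-torsion and fibered knots}, arXiv:2512.24206.

\bibitem[Bow71]{Bow} R.~Bowen, \emph{Entropy for group endomorphisms and homogeneous spaces}, Trans. Amer. Math. Soc. \textbf{153} (1971).

\bibitem[BD95]{BD} P.~J. Braam and S.~K. Donaldson, \emph{Floer's work on instanton homology, knots and surgery}, The Floer Memorial Volume, Birkh\"auser, 1995.

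\bibitem[Bro98]{Bro} R.~J. Brown, \emph{Anosov mapping class actions on the $SU(2)$-representation variety of a punctured torus}, Ergodic Theory Dynam. Systems \textbf{18} (1998).

\bibitem[Can09]{Can} S.~Cantat, \emph{Bers and H\'enon, Painlev\'e and Schr\"odinger}, Duke Math. J. \textbf{149} (2009).

\bibitem[CGG24]{CGG} E.~\c{C}ineli, V.~L. Ginzburg and B.~Z. G\"urel, \emph{Topological entropy of Hamiltonian diffeomorphisms: a persistence homology and Floer theory perspective}, Math. Z. \textbf{308} (2024).

\bibitem[DS]{DS} A.~Daemi and C.~Scaduto, \emph{On symplectic aspects of $SU(2)$ character varieties for punctured surfaces}, arXiv:2609.28907.

\bibitem[FLP12]{FLP} A.~Fathi, F.~Laudenbach and V.~Po\'enaru, \emph{Thurston's work on surfaces}, Princeton University Press, 2012.

\bibitem[FT18]{FT} S.~Fomin and D.~Thurston, \emph{Cluster algebras and triangulated surfaces. Part II: Lambda lengths}, Mem. Amer. Math. Soc. \textbf{255} (2018).

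\bibitem[FS05]{FS} U.~Frauenfelder and F.~Schlenk, \emph{Volume growth in the component of the Dehn--Seidel twist}, Geom. Funct. Anal. \textbf{15} (2005).

\bibitem[Fri86]{Fri} D.~Fried, \emph{Word maps, isotopy and entropy}, Trans. Amer. Math. Soc. \textbf{296} (1986).

\bibitem[GL]{GL} S.~Ghosh and Z.~Li, \emph{Decomposing sutured monopole and instanton Floer homologies}, arXiv:1910.10842.

\bibitem[Gol86]{Gol86} W.~M. Goldman, \emph{Invariant functions on Lie groups and Hamiltonian flows of surface group representations}, Invent. Math. \textbf{85} (1986).

\bibitem[Gol97]{Gol97} W.~M. Goldman, \emph{Ergodic theory on moduli spaces}, Ann. of Math. \textbf{146} (1997).

\bibitem[Gol06]{Gol06} W.~M. Goldman, \emph{Mapping class group dynamics on surface group representations}, Proc. Sympos. Pure Math. \textbf{74} (2006).

\bibitem[GX11]{GX} W.~M. Goldman and E.~Z. Xia, \emph{Ergodicity of mapping class group actions on $SU(2)$-character varieties}, Geometry, Rigidity, and Group Actions, University of Chicago Press, 2011.

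\bibitem[Had11]{Had} A.~Hadari, \emph{Algebraic entropy and the action of mapping class groups on character varieties}, Adv. Math. \textbf{226} (2011).

\bibitem[Hat91]{Hat} A.~Hatcher, \emph{On triangulations of surfaces}, Topology Appl. \textbf{40} (1991).

\bibitem[HK18]{HK} C.~M. Herald and P.~Kirk, \emph{Holonomy perturbations and regularity for traceless $SU(2)$ character varieties of tangles}, Quantum Topol. \textbf{9} (2018).

\bibitem[KS02]{KS} M.~Khovanov and P.~Seidel, \emph{Quivers, Floer cohomology, and braid group actions}, J. Amer. Math. Soc. \textbf{15} (2002).

\bibitem[KM10]{KM:suture} P.~B. Kronheimer and T.~S. Mrowka, \emph{Knots, sutures, and excision}, J. Differential Geom. \textbf{84} (2010).

\bibitem[KM11a]{KM:YAFT} P.~B. Kronheimer and T.~S. Mrowka, \emph{Knot homology groups from instantons}, J. Topol. \textbf{4} (2011).

\bibitem[KM11b]{KM:Kh} P.~B. Kronheimer and T.~S. Mrowka, \emph{Khovanov homology is an unknot-detector}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{113} (2011).

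\bibitem[Li21]{Li} Z.~Li, \emph{Knot homologies in monopole and instanton theories via sutures}, J. Symplectic Geom. \textbf{19} (2021).

\bibitem[LY22]{LY} Z.~Li and F.~Ye, \emph{Instanton Floer homology, sutures, and Heegaard diagrams}, J. Topol. \textbf{15} (2022); arXiv:2010.07836.

\bibitem[LOT13]{LOT} R.~Lipshitz, P.~S. Ozsv\'ath and D.~P. Thurston, \emph{A faithful linear-categorical action of the mapping class group of a surface with boundary}, J. Eur. Math. Soc. \textbf{15} (2013).

\bibitem[Sca15]{Sca} C.~W. Scaduto, \emph{Instantons and odd Khovanov homology}, J. Topol. \textbf{8} (2015).

\bibitem[Smi12]{Smi} I.~Smith, \emph{Floer cohomology and pencils of quadrics}, Invent. Math. \textbf{189} (2012).

\bibitem[Str12]{Street} E.~J. Street, \emph{Towards an instanton Floer homology for tangles}, Ph.D. thesis, Harvard University, 2012.

\bibitem[Xie18]{AHI} Y.~Xie, \emph{Instantons and annular Khovanov homology}, arXiv:1809.01568.

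\bibitem[Xie21]{Xie:earrings} Y.~Xie, \emph{Earrings, sutures, and pointed links}, Int. Math. Res. Not. (2021).

\bibitem[Yom87]{Yom} Y.~Yomdin, \emph{Volume growth and entropy}, Israel J. Math. \textbf{57} (1987).

\end{thebibliography}

\end{document}
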